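\documentclass[conference]{IEEEtran}
\usepackage{cite}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dec}{\mathcal{D}}
\newcommand{\hold}{\mathsf{hold}}
\newcommand{\pass}{\mathsf{pass}}
\newcommand{\idle}{\mathsf{idle}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{Locality-Preserving Quantum Gap Amplification from Expanders and Secret Sharing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\sloppy
\maketitle

\begin{abstract}
A local Hamiltonian defines a test for quantum states: choose a random term and measure it. The ground energy is the smallest probability that this test rejects. Gap amplification raises a small rejection probability, and Dinur's proof of the PCP theorem depends on doing so without raising the number of queries. For Hamiltonians, the known procedures either increase the locality or are proved to amplify only the combinatorial gap. We give a procedure that amplifies the ground energy itself and outputs a 2-local Hamiltonian of degree 4. For any bounded-degree input and any $T\ge2$, ground energy $\eps$ becomes at least $\min(T\eps,1/100)$ and at most $\poly(T)\,\eps$. The number of terms and the number of qubits per site grow by a factor $\poly(T)$, independent of the system size. With a larger constant degree, $1/100$ can be replaced by any constant below $1/2$. As a consequence, the quantum PCP conjecture reduces to alphabet reduction for bounded-degree Hamiltonians.
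\end{abstract}

\section{Introduction}
\label{sec:intro}

Local testing grew out of the study of probabilistically checkable proofs (PCPs) \cite{AS,ALMSS}. A locally testable code (LTC) is a system of constraints designed so that a few random queries detect every word that is far from a solution. LTCs with constant rate, distance and locality were obtained from Tanner codes \cite{DELLM,PK} and, by Lin and Hsieh, from lossless expanders \cite{LH}. Higher-dimensional versions of these product constructions led to almost good quantum LTCs \cite{DLV} and recently to good ones \cite{GJ,CHLT}.

A main motivation for the quantum side of this work is the quantum PCP conjecture \cite{AAV}. The conjecture asks for more than a code. One has to start from an arbitrary system of local quantum constraints, which need not commute, and make it testable. Classically, Dinur \cite{Dinur} does this by repeating three steps: degree reduction, gap amplification and alphabet reduction. Her amplification step multiplies the rejection probability by a large constant. It enlarges the alphabet, but the tester still reads only two symbols.

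That step copies each variable to many places, which cannot be done with a qudit. The quantum amplification of Aharonov, Arad, Landau and Vazirani \cite{AALV} avoids copying by reading more qudits, and so does the later procedure of \cite{BMVZ}. Bafna, Nguyen and Zhang \cite{BNZ} recently gave a procedure that keeps the locality fixed, and proved that it amplifies the combinatorial gap. This is the fraction of terms that must be deleted before the others can be satisfied exactly. The conjecture concerns the ground energy, which can be far smaller, because a state can violate many terms by a tiny amount each. In this work we amplify the ground energy while keeping the locality at 2.

\subsection{Main results and technical tools}

Given a bounded-degree local Hamiltonian $H$ and a number $T$, we construct a 2-local Hamiltonian $H'$ of degree 4 whose ground energy satisfies
\[
 \min(T\eps(H),1/100)\le\eps(H')\le\poly(T)\,\eps(H).
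\]
In particular, zero energy is preserved. The number of terms and the number of qubits per site grow by $\poly(T)$. This supplies quantum versions of Dinur's amplification step and of degree reduction from any constant degree. It does not prove the quantum PCP conjecture, since alphabet reduction remains open. We show that an alphabet reduction with bounded-degree output would suffice, even if it loses a small power of the number of qubits per site.

The construction has three ingredients.

The first is quantum secret sharing on an expander. Each qudit is split into shares, which are stored at the sites of a graph obtained by Dinur's powering. Deleting a fraction $\beta$ of the edges disconnects the shares of only a much smaller fraction of the terms.

The second is a way of lending shares. A term cannot be checked while the shares are apart, so they travel in superposition, and the term is checked when enough of them meet. A dishonest state can then hide a share behind an edge whose term it violates. We limit the damage by storing many copies of the whole system and letting each route borrow only one copy at a time. Most copies stay out of reach of the violated edges. The copies are never compared with each other.

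The third is a sampling argument. Meetings are rare, so we take many replicas of the construction, and an edge rejects if any replica rejects. In the analysis we measure all replicas but one. This produces a classical set of violated edges, and the unmeasured replica has very little energy on the other edges. The argument needs no commutation between the terms.

\subsection{Outline}

Section~\ref{sec:prelim} fixes notation and states the results that we quote. Section~\ref{sec:main} gives the construction and proves the main theorem from four lemmas. These lemmas are proved in the appendices.

\section{Preliminary}
\label{sec:prelim}

\subsection{Local Hamiltonians}

\begin{definition}[Local Hamiltonian]
A $(k,D,d)$-Hamiltonian with $m$ terms is an operator
\[
 H=\frac1m\sum_{e=1}^m h_e,\qquad 0\le h_e\le I,
\]
on qudits of dimension at most $d$, where $d\ge2$. Each term acts on between $1$ and $k$ qudits, and each qudit occurs in between $1$ and $D$ terms. We call $k$ the locality and $D$ the degree. The ground energy $\eps(H)$ is the smallest eigenvalue of $H$.
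\end{definition}

We write $i\in e$ if the term $h_e$ acts on qudit $i$. In statements about running time, matrix entries have rational real and imaginary parts. Logarithms are to base 2.

The quantum PCP conjecture states that, for some constant locality and qudit dimension, approximating $\eps(H)$ to within some constant is QMA-hard. The following inverse-polynomial version is Kitaev's theorem in bounded-degree form, applied to a verifier with exponentially small error.

\begin{fact}[\cite{KSV,AGIK}]
\label{fact:qma}
There are constants $k,D,d$ with the following property. For every problem in QMA, an input of length $N$ can be mapped in polynomial time to a $(k,D,d)$-Hamiltonian $H$ with $\eps(H)\le2^{-N}$ for yes-instances and $\eps(H)\ge1/\poly(N)$ for no-instances.
\end{fact}

\subsection{Graphs}

Graphs may have parallel edges, and a walk is a sequence of edges that may repeat vertices. We use two standard kinds of expanders.

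\begin{fact}[\cite{Dinur,HLW}]
\label{fact:spectral}
There are constants $\Delta_0$ and $\lambda_0<1$ such that, for every $n$, one can construct in time $\poly(n)$ a $\Delta_0$-regular graph on $n$ vertices, with loops allowed, whose random walk has norm at most $\lambda_0$ on functions of mean zero.
\end{fact}

\begin{fact}[\cite{Bollobas}]
\label{fact:cubic}
For every sufficiently large even $M$ there is a 3-regular simple graph on $M$ vertices in which at least $\min(|J|,M-|J|)/6$ edges leave each vertex set $J$.
\end{fact}

\subsection{Quantum secret sharing}

A subset $Q\subseteq[R]$ is a \emph{majority} if $|Q|>R/2$.

\begin{fact}[\cite{CGL}]
\label{fact:sharing}
For all $d$ and $R$ there are $q\le2\max(d,R)$ and an encoding isometry $\CC^d\to(\CC^q)^{\otimes R}$ with the following property. For every majority $Q$ there is a channel $\Dec_Q$ from the factors in $Q$ to $\CC^d$ such that encoding, discarding the other factors and applying $\Dec_Q$ is the identity channel. The Kraus operators of $\Dec_Q$ have entries in $\{0,1\}$.
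\end{fact}

For odd $R$ this is the polynomial threshold scheme over a prime field. Its decoder applies an invertible linear map over that field and keeps one register. If the value of this register is outside the first $d$ basis states, we reset it. For even $R$, use the scheme for $R-1$ and add one factor in a fixed state.

\section{Main Result: Gap amplification for local Hamiltonians}
\label{sec:main}

\begin{theorem}[Gap amplification]
\label{thm:main}
There is an absolute constant $\kappa$, and for all $k,D$ there is a constant $C$, such that the following holds. For every $T\ge2$ and every $(k,D,d)$-Hamiltonian $H$ with $m$ terms, there is a $(2,4,d')$-Hamiltonian $H'$ with $m'$ terms such that
\begin{itemize}
\item $m'\le CT^\kappa m$,
\item $\log d'\le CT^\kappa\log d$,
\item $\eps(H')\le CT^\kappa\eps(H)$,
\item $\eps(H')\ge\min(T\eps(H),1/100)$.
\end{itemize}
For fixed $k,D,d,T$, the map $H\mapsto H'$ runs in polynomial time and multiplies the bit length of the matrix entries by at most a constant.

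For any $\eta>0$, the same holds with $1/2-\eta$ in place of $1/100$, if the degree 4 is replaced by a constant depending only on $\eta$, and $C$ may also depend on $\eta$.
\end{theorem}

To state the consequence for the quantum PCP conjecture, we name the missing step.

\begin{definition}[Alphabet reduction]
An alphabet reduction from $d$ to $(k_0,D_0,d_0)$ with loss $A$ is a polynomial-time map $H\mapsto\widetilde H$ from $(2,4,d)$-Hamiltonians to $(k_0,D_0,d_0)$-Hamiltonians such that
\[
 \eps(H)/A\le\eps(\widetilde H)\le C_d\,\eps(H),
\]
and such that the number of terms and the bit length of the entries grow by a factor at most $C_d$. The constant $C_d$ may depend on $d$ in any way.
\end{definition}

The classical counterpart has a loss independent of $d$ \cite{Dinur}. Less than that is needed.

\begin{corollary}
\label{cor:pcp}
There is an absolute constant $\alpha>0$ with the following property. For all $k_0,D_0,d_0$ there is $d_1$ such that, if for a single $d\ge d_1$ there is an alphabet reduction from $d$ to $(k_0,D_0,d_0)$ with loss $(\log d)^\alpha$, then the quantum PCP conjecture is true.
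\end{corollary}

We obtain Theorem~\ref{thm:main} by repeating a step with a fixed gain. For this to cost only $\poly(T)$, the constants of the step must not depend on $d$.

\begin{proposition}[One step]
\label{prop:step}
Fix $k,D$ and $0<\eta<1/4$. There are constants $C$ and $M$ such that every $(k,D,d)$-Hamiltonian $H$ with $m$ terms has a 2-local counterpart $H'$ with $m'\le Cm$, $\log d'\le C\log d$ and
\[
 \min\Big(50\,\eps(H),\frac{\theta}{1+\eta}\Big)\le\eps(H')\le C\eps(H).
\]
Here we may choose either of two cases:
\begin{itemize}
\item \emph{sparse case}: $H'$ has degree $4$ and $\theta=(1/2-\eta)/48$;
\item \emph{dense case}: $H'$ has degree $M$ and $\theta=1/2-\eta$.
\end{itemize}
For fixed $d$, the map is efficient in the sense of Theorem~\ref{thm:main}.
\end{proposition}

In the construction and its analysis, a \emph{constant} depends only on $k,D,\eta$, and never on $m$ or $d$.

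\subsection{Construction of the new Hamiltonian}
\label{sec:construction}

\subsubsection{The host graph}

The interaction graph of $H'$ is a loopless graph $X$ with edge set $E$. We call it the \emph{host} and call its vertices \emph{sites}. A \emph{share} is a pair $\sigma=(i,r)$, where $i$ is a qudit of $H$ and $r\in[R]$. Each share is assigned a site, called its \emph{home}. For $B\subseteq E$, write $\beta(B)=|B|/|E|$.

Suppose that we are given $B\subseteq E$ and a majority $Q_i$ of the shares of each qudit $i$. A term $e$ is \emph{served} if there is a site $y$ with the following property. For every $i\in e$, the home of every share in $Q_i$ is joined to $y$ by a walk that avoids $B$ and has length between $1$ and $L$.

\begin{lemma}[Host graph]
\label{lem:host}
There are constants $R,L$ and $M\ge4$ such that, in either case of Proposition~\ref{prop:step}, one can construct in polynomial time a host and homes with the following properties.
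\begin{itemize}
\item $X$ is 4-regular in the sparse case and $M$-regular in the dense case.
\item $m\le|E|\le4(k+1)Mm$.
\item Each site is the home of at most $R$ shares.
\item For every $B\subseteq E$ with $\beta(B)\le\theta$, there are majorities $Q_i$ for which at most $\beta(B)m/200$ terms are not served.
\end{itemize}
\end{lemma}

The proof is in Appendix~\ref{app:host}.

A \emph{leg} of a share $\sigma$ is a walk of length between $1$ and $L$ that starts at the home of $\sigma$. Legs of different shares are regarded as different. Choose a constant $\Lambda$ such that each share has at most $\Lambda$ legs and each edge lies on at most $\Lambda$ legs. Then set
\begin{equation}
\label{eq:c}
 c=800(k+1)DM\Lambda .
\end{equation}
This is the number of \emph{copies} of each share that we store.

\subsubsection{The registers}

Take $q$ from Fact~\ref{fact:sharing}. Each share has a \emph{hub}, located at its home. A leg of length $n$ has \emph{cells} $1,\dots,n$, and cell $p$ is located at the site reached after $p$ steps. The hub and the cells of a share together form its \emph{spider}.

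The hub records which copy it has lent to each leg, and it stores the other copies. Its space is
\[
 \bigoplus_{z}\ \bigotimes_{a\in[c]\setminus\{z_\ell\}_\ell}\CC^q .
\]
Here $z$ ranges over the lists with one entry $z_\ell\in\{0,1,\dots,c\}$ for each leg $\ell$, in which the nonzero entries are distinct. The entry $0$ means that nothing is lent to that leg.

The space of a cell is a direct sum over its \emph{labels}:
\begin{itemize}
\item $\idle$, with space $\CC$;
\item $\hold_a$ for $a\in[c]$, with space $\CC^q$, meaning that copy $a$ is here;
\item $\pass_a$ for $a\in[c]$, with space $\CC$, meaning that copy $a$ is further along the leg.
\end{itemize}
The last cell of a leg has no labels $\pass_a$. We regard the hub as cell $0$ of each leg $\ell$, with label $\idle$ if $z_\ell=0$ and label $\pass_{z_\ell}$ otherwise.

One \emph{replica} is the tensor product of all the spiders.

\subsubsection{The elementary terms}

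A replica has three kinds of elementary terms. Each is attached to an edge of $X$ and acts only on registers located at the ends of that edge.

\emph{Syntax terms.} For consecutive cells $p,p+1$ of a leg, where $p\ge0$, take the projector onto all pairs of labels other than
\[
\begin{gathered}
 (\idle,\idle),\quad(\hold_a,\idle),\\
 (\pass_a,\hold_a),\quad(\pass_a,\pass_a),\qquad a\in[c].
\end{gathered}
\]

\emph{Move terms.} For consecutive cells $p,p+1$ of a leg $\ell$ and for $a\in[c]$, define a partial isometry $U$ that moves copy $a$ one step outward. If $p\ge1$, it is
\[
 |\hold_a,v\rangle|\idle\rangle\mapsto|\pass_a\rangle|\hold_a,v\rangle,
 \qquad v\in\CC^q .
\]
If $p=0$, it applies when $z_\ell=0$, no entry of $z$ equals $a$, and cell $1$ is $\idle$. It sets $z_\ell=a$, gives cell $1$ the label $\hold_a$, and transfers copy $a$ from the hub to that cell. In both cases the initial and final spaces of $U$ are orthogonal. The move term is the projector
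\[
 \tfrac12\,(U^\dagger U+UU^\dagger-U-U^\dagger).
\]
A syntax or move term is attached to the edge that the leg follows between the two cells.

\emph{Checks.} A check is specified by a term $e$ of $H$, a site $y$, a majority $Q_i$ for each $i\in e$, and one leg ending at $y$ for each share in these majorities. It acts on the last cells of these legs. On the subspace where all these cells have the same label $\hold_a$, it acts on the registers they hold as
\[
 \Big(\bigotimes_{i\in e}\Dec_{Q_i}\Big)^{\!\dagger}(h_e).
\]
On all other label patterns it is zero. A check lies between $0$ and $I$. We include every possible check, and attach each to the last edge of one of its legs.

Choose a constant $W$ that bounds both the number of elementary terms attached to an edge and the number of checks for a term $e$. For $f\in E$, define
\[
 K_f=\frac1W\sum_{A\text{ attached to }f}A .
\]
Then $0\le K_f\le I$.

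\subsubsection{The replicas}

Take $S=2Ms+1$ replicas, where the constant $s$ is chosen in the proof of soundness. The qudit of $H'$ at a site consists of the registers located at that site in all the replicas. Finally, set
\begin{equation}
\label{eq:new}
 H'=\frac1{|E|}\sum_{f\in E}h'_f,\qquad
 h'_f=I-(I-K_f)^{\otimes S}.
\end{equation}
Thus the term $h'_f$ tests the edge $f$ in every replica and rejects if any of these tests rejects.

\subsection{Proof of Theorem~\ref{thm:main}}

We first verify the claims of Proposition~\ref{prop:step} one at a time, and then iterate.

\begin{proof}[Proof of locality, size and dimension]
The term $h'_f$ acts on the two ends of $f$ and lies between $0$ and $I$. Lemma~\ref{lem:host} gives the degree and the number of terms.

A site carries a constant number of hubs and cells. A hub has dimension at most $(c+1)^\Lambda q^c$, and a cell has dimension at most $1+c+cq$. Since $q\le2\max(d,R)$, we get $\log d'\le C\log d$.

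Each $K_f$ is an affine function, with rational coefficients, of the entries of a constant number of terms of $H$. So the entries of $h'_f$ are polynomials of degree at most $S$ in those entries. For fixed $d$ this gives the claims about running time and bit length.
\end{proof}

\begin{proof}[Proof of completeness]
Let $\psi$ be a ground state of $H$. Take $c$ copies of $\psi$ and encode every qudit by Fact~\ref{fact:sharing}. This gives $c$ registers for each share. Put each spider in the uniform superposition of all legal placements of its $c$ registers, as in Lemma~\ref{lem:spider} of Appendix~\ref{app:technical} with every leg active.

All syntax and move terms vanish on this state. A check for $e$ has expectation $\sum_a p_a\langle\psi|h_e|\psi\rangle$, where $p_a$ is the probability that all its cells have label $\hold_a$. These events are disjoint, so $\sum_ap_a\le1$. There are at most $W$ checks for $e$, and therefore
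\[
 \sum_f\langle K_f\rangle\le\sum_e\langle\psi|h_e|\psi\rangle=m\,\eps(H).
\]
Use this state in every replica. Then $\langle h'_f\rangle\le S\langle K_f\rangle$. Since $|E|\ge m$, we get $\eps(H')\le S\eps(H)$.
\end{proof}

\begin{proof}[Proof of soundness]
For $B\subseteq E$ and a state $\rho$ of one replica, write
\begin{equation}
\label{eq:residual}
 \mathcal E(B,\rho)=\frac1{|E|}\sum_{f\notin B}\tr(\rho K_f).
\end{equation}
Lemma~\ref{lem:broken} in Appendix~\ref{app:broken} gives a constant $C_1$, independent of $s$, such that
\[
 \eps(H)\le\beta(B)/100+C_1\mathcal E(B,\rho)
 \quad\text{if }\beta(B)\le\theta .
\]
Hence, for all $B$ and $\rho$,
\begin{equation}
\label{eq:pointwise}
 \beta(B)+100\,C_1\mathcal E(B,\rho)\ge\min(100\,\eps(H),\theta).
\end{equation}

Apply Lemma~\ref{lem:replica} in Appendix~\ref{app:technical} to a ground state of $H'$. It gives a random pair $(B,\rho_B)$ with
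\[
 \EE\,\beta(B)\le\eps(H'),\qquad
 \EE\,\mathcal E(B,\rho_B)\le\frac{\eps(H')}{s+1}.
\]
Choose $s\ge100\,C_1/\eta$ and take expectations in \eqref{eq:pointwise}. We obtain
\[
 (1+\eta)\,\eps(H')\ge\min(100\,\eps(H),\theta).
\]
This completes the proof of Proposition~\ref{prop:step}.
\end{proof}

\begin{proof}[Proof of polynomial overhead]
Use the sparse case with $\eta=1/100$. Then $\theta/(1+\eta)>1/100$. Apply the step $j=\lceil\log_{50}T\rceil$ times. By induction, the final ground energy is at least $\min(50^j\eps(H),1/100)$.

The first step has a constant $C$ that depends on $k,D$. Every later step has input of locality 2 and degree 4, so it has one absolute constant $C_*\ge50$, whatever the current qudit dimension is. The number of terms, the logarithm of the dimension and the ground energy each grow by a factor at most
\[
 CC_*^{\,j-1}\le CT^\kappa,\qquad\kappa=\log_{50}C_* .
\]

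For the last assertion of the theorem, assume $\eta<1/2$ and apply one more step, in the dense case with parameter $\eta/2$. Its input has locality 2 and degree 4, so its constants depend only on $\eta$. Since $50/100=1/2$ and $(1/2-\eta/2)/(1+\eta/2)\ge1/2-\eta$, its output has ground energy at least $\min(T\eps(H),1/2-\eta)$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:pcp}}

\begin{proof}
Let $\alpha=1/(2\kappa)$. Enlarge $k_0,D_0,d_0$, if necessary, so that they cover the instances of Fact~\ref{fact:qma}. Put $A=(\log d)^\alpha$ and $T=2A$. With $C$ the constant of Theorem~\ref{thm:main} for $k_0,D_0$, we have
\[
 CT^\kappa\log d_0=C\,2^\kappa(\log d)^{1/2}\log d_0\le\log d
\]
for all sufficiently large $d$. So we may apply Theorem~\ref{thm:main} and then the alphabet reduction.

This round maps $(k_0,D_0,d_0)$-Hamiltonians to Hamiltonians of the same kind. It turns ground energy $\eps$ into at least $\min(2\eps,1/(100A))$. It multiplies the ground energy, the number of terms and the bit length of the entries by at most a constant.

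Apply $O(\log N)$ rounds to an instance from Fact~\ref{fact:qma}. The total time is polynomial. A yes-instance ends with ground energy at most $2^{-N}\poly(N)$. A no-instance ends with ground energy at least the constant $1/(100A)$.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

\subsection{Summary}

The ground energy of a bounded-degree local Hamiltonian can be amplified by any factor $T$, up to an absolute constant, with 2-local terms, degree 4 and overhead $\poly(T)$. For bounded-degree Hamiltonians, alphabet reduction is now the only step of Dinur's proof without a quantum version.

\subsection{Discussion}

The earlier quantum procedures differ from ours in what they pay and in what they amplify. In \cite{AALV}, the new tester measures the terms along a walk. In \cite{BMVZ}, it measures one term in each of several copies of the system. Both amplify the energy, with a locality that grows with the gain. In \cite{BNZ}, fault-tolerant computation keeps the locality fixed, and the guarantee concerns the combinatorial gap. Our Lemma~\ref{lem:broken} is also a statement about deleting terms. It bounds the energy that remains after the deletion, with a constant that does not depend on the system size. This is why a constant number of replicas suffices to amplify the energy.

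Several parts of the construction come from earlier work. The host is Dinur's powered graph \cite{Dinur}, with walks of random length as in \cite{Radhakrishnan} and the expander replacement of \cite{PY}. Fault-tolerant routing is used for classical PCPs in \cite{BMV}. Fitzsimons and Vidick \cite{FV} used an error-correcting code to distribute a quantum witness that cannot be copied. The move terms are Feynman--Kitaev terms \cite{KSV}, and carrying a qudit along a line of labeled cells follows \cite{AGIK}. Equation~\eqref{eq:new} is a form of tensor product amplification in which all replicas test the same edge. To our knowledge, the limit of one copy per leg, and its combination with the sampling argument, are new.

As in the good LTCs of \cite{DELLM,PK,LH}, the proof uses a two-dimensional structure together with expansion. Here the structure is that the walks through a given edge form a product of their two halves.

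The qudit dimension matters in reading Theorem~\ref{thm:main}. Taking $T=\poly(N)$ gives a constant gap with polynomially many qubits per site, which by itself is not a new hardness result. The theorem is useful for Dinur's iteration because a constant gain has a constant cost, however small the initial energy is.

\subsection{Future work}

The main open problem is the alphabet reduction of Corollary~\ref{cor:pcp}. Our exponent $\kappa$ is very large, so the permitted loss is a very small power. A more economical construction would weaken that hypothesis.

Two other questions concern the limits of the theorem. Our method stops at energy $1/2$, because two disjoint sets of shares cannot both recover a qudit. We do not know whether 2-local amplification can go beyond this value. We also do not know whether inputs of unbounded degree can be handled with a qudit dimension independent of the degree.

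\begin{thebibliography}{99}

\bibitem{AS} S.~Arora and S.~Safra, ``Probabilistic checking of proofs: A new characterization of NP,'' \emph{J. ACM}, vol.~45, no.~1, 1998.

\bibitem{ALMSS} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy, ``Proof verification and the hardness of approximation problems,'' \emph{J. ACM}, vol.~45, no.~3, 1998.

\bibitem{DELLM} I.~Dinur, S.~Evra, R.~Livne, A.~Lubotzky, and S.~Mozes, ``Locally testable codes with constant rate, distance, and locality,'' in \emph{STOC}, 2022.

\bibitem{PK} P.~Panteleev and G.~Kalachev, ``Asymptotically good quantum and locally testable classical LDPC codes,'' in \emph{STOC}, 2022.

\bibitem{LH} T.-C.~Lin and M.-H.~Hsieh, ``$c^3$-locally testable codes from lossless expanders,'' in \emph{ISIT}, 2022.

\bibitem{DLV} I.~Dinur, T.-C.~Lin, and T.~Vidick, ``Expansion of high-dimensional cubical complexes with application to quantum locally testable codes,'' arXiv:2402.07476, 2024.

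\bibitem{GJ} W.~Gay and F.~Granha Jeronimo, ``Asymptotically good quantum locally testable codes,'' arXiv:2609.20780, 2026.

\bibitem{CHLT} Y.~Chen, M.~M.-Y.~Huang, Y.~Liu, and E.-C.~Tang, ``Cubical sheaf complexes with constant expansion with applications to asymptotically good qLTCs,'' arXiv:2609.28028, 2026.

\bibitem{AAV} D.~Aharonov, I.~Arad, and T.~Vidick, ``The quantum PCP conjecture,'' \emph{ACM SIGACT News}, vol.~44, no.~2, 2013.

\bibitem{Dinur} I.~Dinur, ``The PCP theorem by gap amplification,'' \emph{J. ACM}, vol.~54, no.~3, 2007.

\bibitem{AALV} D.~Aharonov, I.~Arad, Z.~Landau, and U.~Vazirani, ``The detectability lemma and quantum gap amplification,'' in \emph{STOC}, 2009.

\bibitem{BMVZ} T.~Bergamaschi, T.~Metger, T.~Vidick, and T.~Zhang, ``Derandomised tensor product gap amplification for quantum Hamiltonians,'' arXiv preprint, 2025.

\bibitem{BNZ} M.~Bafna, Q.~T.~Nguyen, and T.~Zhang, ``Gap amplification for local Hamiltonians with combinatorial soundness,'' arXiv:2610.04952, 2026.

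\bibitem{KSV} A.~Kitaev, A.~Shen, and M.~Vyalyi, \emph{Classical and Quantum Computation}. AMS, 2002.

\bibitem{AGIK} D.~Aharonov, D.~Gottesman, S.~Irani, and J.~Kempe, ``The power of quantum systems on a line,'' \emph{Commun. Math. Phys.}, vol.~287, 2009.

\bibitem{HLW} S.~Hoory, N.~Linial, and A.~Wigderson, ``Expander graphs and their applications,'' \emph{Bull. AMS}, vol.~43, 2006.

\bibitem{Bollobas} B.~Bollob\'as, ``The isoperimetric number of random regular graphs,'' \emph{European J. Combin.}, vol.~9, 1988.

\bibitem{CGL} R.~Cleve, D.~Gottesman, and H.-K.~Lo, ``How to share a quantum secret,'' \emph{Phys. Rev. Lett.}, vol.~83, 1999.

\bibitem{Radhakrishnan} J.~Radhakrishnan, ``Gap amplification in PCPs using lazy random walks,'' in \emph{ICALP}, 2006.

\bibitem{PY} C.~Papadimitriou and M.~Yannakakis, ``Optimization, approximation, and complexity classes,'' \emph{J. Comput. Syst. Sci.}, vol.~43, 1991.

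\bibitem{BMV} M.~Bafna, D.~Minzer, N.~Vyas, and Z.~Yun, ``Quasi-linear size PCPs with small soundness from HDX,'' in \emph{STOC}, 2025.

\bibitem{FV} J.~Fitzsimons and T.~Vidick, ``A multiprover interactive proof system for the local Hamiltonian problem,'' in \emph{ITCS}, 2015.

\end{thebibliography}

\appendices

\section{Construction of the host graph}
\label{app:host}

This appendix proves Lemma~\ref{lem:host}. The argument is entirely classical.

\subsection{The graph and the homes}

Let $V$ consist of the qudits and the terms of $H$, so $m\le|V|\le(k+1)m$. Join each term to its qudits. Add loops to make this graph regular, and add the edges of the expander of Fact~\ref{fact:spectral}. The resulting graph $\Gamma$ has constant degree $\Delta$. Its random walk has norm at most $\lambda$ on functions of mean zero, for a constant $\lambda<1$. We view each edge of $\Gamma$ as two opposite arcs and each loop as one arc, so there are $\Delta|V|$ arcs.

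Let $t$ be a large even constant, to be chosen below. Put
\[
 M=t^2\Delta^{2t-1},\qquad R=t\Delta^{t-1}M,\qquad L=12RM .
\]
Define a bipartite graph $P$ whose left and right vertex sets are copies of $V$. It has one edge for each triple $(w,j,j')$, where $w$ is a walk of $2t-1$ arcs in $\Gamma$ with vertices $w_0,\dots,w_{2t-1}$, and $0\le j,j'<t$. This edge joins $w_0$ on the left to $w_{j+j'+1}$ on the right. The graph $P$ is $M$-regular and has $|V|M$ edges.

In the dense case, $X=P$. In the sparse case, replace each vertex of $P$ by a \emph{cloud} of $M$ sites, one for each incident edge. Each edge of $P$ now joins the two sites that correspond to it. Put the graph of Fact~\ref{fact:cubic} on each cloud. The result $X$ is 4-regular and has $4|V|M$ edges. In both cases every site is a left site or a right site, and the bounds on $|E|$ hold.

Consider the following experiment.
\begin{enumerate}
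\item Choose a uniformly random edge $f=(w,j,j')$ of $P$.
\item Choose $(r,r')$ uniformly among the pairs with $0\le r,r'<t$ and $r+r'=j+j'$. Let $g$ be the arc of $w$ from $w_r$ to $w_{r+1}$.
\item In the dense case, let $x,y$ be the left and right ends of $f$. In the sparse case, choose $x,y$ independently and uniformly from the clouds of these ends.
\end{enumerate}

The triple $(w,r,r')$ is uniform. So $g$ is a uniform arc, independent of $(r,r')$. Suppose that $g$ goes from $i$ to $e$. The left end of $f$ is obtained by walking $r$ steps backward from $i$, and the right end by walking $r'$ steps forward from $e$. These two walks, including their lengths, are independent. Hence, given $g$, the pair $(x,y)$ has a product distribution
\begin{equation}
\label{eq:product}
 \mu_i\times\nu_e ,
\end{equation}
where $\mu_i$ depends only on $i$ and $\nu_e$ only on $e$.

All probabilities of $\mu_i$ and $\nu_e$ are multiples of $1/R$, so their supports have size at most $R$. Assign the homes so that exactly $R\mu_i(x)$ shares of qudit $i$ have home $x$. The walk on $\Gamma$ is doubly stochastic, which gives $\sum_{i\in V}\mu_i(x)\le1$. Thus each site is the home of at most $R$ shares.

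\subsection{Most arcs survive the deletion}

Fix $B\subseteq E$ with $\beta=\beta(B)\le\theta$. Call a left site and a right site \emph{linked} if a walk of length at most $2M$ joins them and avoids $B$. In the experiment above, put
\[
 \phi(f)=\Pr[x,y\text{ not linked}\mid f],\qquad
 b(g)=\EE[\phi(f)\mid g].
\]
Given $f$, the pair $(x,y)$ is independent of $g$. So $b(g)$ is the probability that $x,y$ are not linked, given $g$.

We claim that
\begin{equation}
\label{eq:mean}
 \EE\phi\le48\beta\qquad\text{and}\qquad\EE\phi\le1/2-\eta .
\end{equation}
In the dense case, $\EE\phi\le\beta$, which gives both bounds.

In the sparse case, suppose that $B$ contains $n$ edges of some cloud, and let $J$ range over the components that remain in that cloud. By Fact~\ref{fact:cubic}, two independent uniform sites of the cloud lie in different components with probability
\[
 \sum_J\frac{|J|(M-|J|)}{M^2}
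 \le\sum_J\frac{\min(|J|,M-|J|)}{M}\le\frac{12n}{M}.
\]
The sites $x,y$ are linked if $f\notin B$ and each of them is connected, inside its cloud, to the corresponding end of $f$. The site $x$ and the left end of $f$ are independent uniform sites of a uniform left cloud, and likewise on the right. A union bound gives $\EE\phi\le12|B|/(|V|M)=48\beta$. This proves \eqref{eq:mean}.

Next we show that $b$ is concentrated. Let $u=b-\EE b$, and let $\|\cdot\|$ denote the $L^2$ norm under the uniform distribution. For the arcs $g_1,g_2,\dots$ of a uniform walk in $\Gamma$ and for $l\ge1$, the spectral bound gives
\[
 |\EE\,u(g_p)u(g_{p+l})|\le\lambda^{l-1}\|u\|^2 .
\]
So the average of $u$ over $n$ consecutive arcs has second moment at most $C_\lambda\|u\|^2/n$, where $C_\lambda=1+2/(1-\lambda)$.

The sum $j+j'$ takes $2t-1$ values. If a value arises from $n$ pairs, it has probability $n/t^2$, and $\EE[u(g)\mid f]$ is then an average over $n$ consecutive arcs of $w$. Therefore
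\[
 \EE\big(\EE[u(g)\mid f]\big)^2\le\frac{2C_\lambda}{t}\|u\|^2 .
\]
By Cauchy--Schwarz,
\[
 \|u\|^2=\EE[u(g)\phi(f)]\le\sqrt{2C_\lambda/t}\;\|u\|\,\|\phi\| .
\]
Since $\|\phi\|^2\le\EE\phi\le48\beta$, we get $\|u\|^2\le96C_\lambda\beta/t$.

Call an arc \emph{good} if $b(g)<1/2$. By \eqref{eq:mean} and Chebyshev's inequality, the number of arcs that are not good is at most
\begin{equation}
\label{eq:badarcs}
 \Delta(k+1)m\cdot\frac{96C_\lambda\beta}{t\eta^2}\le\frac{\beta m}{200}.
\end{equation}
We choose $t$ large enough for this inequality and for Fact~\ref{fact:cubic}.

\subsection{Good arcs serve the terms}

Let $g$ be a good arc from a qudit $i$ to a term $e$. Form the bipartite graph of linked pairs between the supports of $\mu_i$ and $\nu_e$. By \eqref{eq:product}, its components $J$ satisfy
\[
 \sum_J\mu_i(J)\nu_e(J)>\tfrac12 .
\]
Hence some component $J_g$ has $\mu:=\mu_i(J_g)>1/2$. Write $\nu=\nu_e(J_g)$. The sum above is at most
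\[
 \mu\nu+(1-\mu)(1-\nu)=\tfrac12+\tfrac12(2\mu-1)(2\nu-1),
\]
so $\nu>1/2$ as well. The component has at most $2R$ sites. Any two of them are therefore joined in $X$ by a walk of length at most $4RM$ that avoids $B$.

For $i\in e$, let $g(i,e)$ be the arc from $i$ to $e$ that represents this incidence. For each qudit $i$, choose a good arc $g_i$ among the arcs $g(i,e)$, if there is one. Let $Q_i$ be the set of shares of $i$ whose homes lie in $J_{g_i}$. This is a majority. If there is no such good arc, let $Q_i$ be any majority.

Suppose that $g(i,e)$ is good for all $i\in e$. Fix $i_0\in e$ and a right site $y\in J_{g(i_0,e)}$. For each $i\in e$, the sets $J_{g_i}$ and $J_{g(i,e)}$ intersect, because both have $\mu_i$-measure above $1/2$. The sets $J_{g(i,e)}$ and $J_{g(i_0,e)}$ intersect, because both have $\nu_e$-measure above $1/2$. So the home of every share in $Q_i$ is joined to $y$ by a walk that avoids $B$ and has length at most $12RM=L$. The length is positive, since homes are left sites. Thus $e$ is served.

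Every term that is not served is therefore the head of an arc that is not good. By \eqref{eq:badarcs}, there are at most $\beta m/200$ such terms. This proves Lemma~\ref{lem:host}. \hfill$\square$

\section{Technical lemmas for Theorem~\ref{thm:main}}
\label{app:technical}

\subsection{The ground space of a spider}

Fix a share $\sigma$ and declare some of its legs \emph{active}. Let $H_\sigma$ be the sum of the syntax and move terms of the active legs. This operator does not change the hub entries $z_\ell$ of the inactive legs. Fix these entries, and let $Z\subseteq[c]$ be the set of their nonzero values. We call the copies in $Z$ \emph{lost}.

A \emph{placement} assigns to each active leg either nothing, or a copy $a\in[c]\setminus Z$ together with a cell $p\ge1$ of that leg. Different legs must receive different copies. Let $\Omega$ be the set of placements, and let $|\Omega\rangle\in\CC^\Omega$ be their uniform superposition. There are at most $N_0=(cL+1)^\Lambda$ placements.

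\begin{lemma}[Spider]
\label{lem:spider}
For fixed inactive hub entries, the subspace on which all active syntax terms vanish is
\begin{equation}
\label{eq:legal}
 \CC^\Omega\otimes\Big(\bigotimes_{a\in[c]\setminus Z}\CC^q\Big)\otimes\mathcal G .
\end{equation}
Here the factor with index $a$ is copy $a$, wherever it is located, and $\mathcal G$ is the space of the cells of the inactive legs. The kernel of $H_\sigma$ consists of the vectors in \eqref{eq:legal} whose first factor is $|\Omega\rangle$. Every nonzero eigenvalue of $H_\sigma$ is at least a constant $\gamma>0$, which depends only on $N_0$.
\end{lemma}

\begin{proof}
Read the labels along an active leg, starting at the hub, and suppose that its syntax terms vanish. If the first label is $\idle$, all labels are $\idle$. If it is $\pass_a$, the labels are
\[
 \pass_a,\dots,\pass_a,\hold_a,\idle,\dots,\idle,
\]
because the last cell cannot have label $\pass_a$. So the allowed label patterns correspond to the placements. In each of them, every copy outside $Z$ is stored in exactly one place, either in the hub or in a cell of an active leg. This gives \eqref{eq:legal}.

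Each active move $U$, and its adjoint, maps this subspace into itself. It changes the placement by one step of one copy and acts as the identity on the other factors. So $H_\sigma$ acts on \eqref{eq:legal} as one half of the Laplacian of a simple graph on $\Omega$, tensored with the identity. This graph is connected, because all copies on active legs can be moved back to the hub one after another. Hence the kernel of its Laplacian is spanned by $|\Omega\rangle$. There are finitely many simple graphs on at most $N_0$ vertices, which gives a uniform lower bound on the nonzero eigenvalues.

The orthogonal complement of \eqref{eq:legal}, for the same inactive hub entries, is also invariant. On it the syntax terms sum to at least $I$, so $H_\sigma\ge I$ there.
\end{proof}

\subsection{From energy to a set of broken edges}

The next lemma uses only that $0\le K_f\le I$, that $K_f$ acts on the ends of $f$, and that $X$ has degree at most $M$. Recall $\mathcal E$ from \eqref{eq:residual}.

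\begin{lemma}[Sampling the replicas]
\label{lem:replica}
Let $\tau$ be any state of the $S=2Ms+1$ replicas, and put $\delta=\tr(\tau H')$. There are a random set $B\subseteq E$ and states $\rho_B$ of one replica such that
\[
 \EE\,\beta(B)\le\delta,\qquad
 \EE\,\mathcal E(B,\rho_B)\le\frac{\delta}{s+1}.
\]
\end{lemma}

\begin{proof}
Color the edges of $X$ greedily with $2M$ colors so that each color class is a matching. Divide the replicas uniformly at random into one \emph{survivor} and $2M$ groups of size $s$, one group for each color.

On every replica in a group, perform the measurement $\{K_f,I-K_f\}$ for all edges $f$ of that color. These measurements act on disjoint registers. Let $B$ be the set of edges for which the outcome $K_f$ occurs at least once. Let $\rho_B$ be the state of the survivor conditioned on $B$.

Fix an edge $f$, and let $G$ be the group of its color. Write $K^j$ for $K_f$ acting on replica $j$. The operators $K^j$ commute and lie between $0$ and $I$. Therefore
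\[
 \Pr[f\in B]=\EE\tr\Big(\tau\Big(I-\prod_{j\in G}(I-K^j)\Big)\Big)
 \le\tr(\tau h'_f).
\]
Averaging over $f$ gives the first claim.

Let $j_0$ be the survivor. The measurements for the other edges act on other registers, so we may sum over their outcomes. This gives
\[
 \EE\big[\mathbf 1_{f\notin B}\tr(\rho_BK_f)\big]
 =\EE\tr\Big(\tau K^{j_0}\prod_{j\in G}(I-K^j)\Big).
\]
Condition on the set $F=G\cup\{j_0\}$. The survivor is then uniform in $F$, which has $s+1$ elements. Moreover,
\[
 \sum_{j_0\in F}K^{j_0}\!\!\prod_{j\in F\setminus\{j_0\}}\!\!(I-K^j)
 \le I-\prod_{j\in F}(I-K^j)\le h'_f .
\]
Indeed, in a common eigenbasis, the first inequality says that exactly one of several independent events is no more likely than at least one of them. Thus
\[
 \EE\big[\mathbf 1_{f\notin B}\tr(\rho_BK_f)\big]\le\frac{\tr(\tau h'_f)}{s+1}.
\]
Averaging over $f$ gives the second claim.
\end{proof}

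\section{Proof of the broken edge lemma}
\label{app:broken}

The remaining lemma says that one replica still tests $H$ after the terms on a set $B$ of edges are removed.

\begin{lemma}[Broken edges]
\label{lem:broken}
There is a constant $C_1$, independent of $s$, such that for every $B\subseteq E$ with $\beta(B)\le\theta$ and every state $\rho$ of one replica,
\[
 \eps(H)\le\frac{\beta(B)}{100}+C_1\,\mathcal E(B,\rho).
\]
\end{lemma}

The idea is to turn $\rho$ into a state for $H$. We repair the spiders on the legs that avoid $B$, choose a random copy, and decode each qudit from one fixed majority. A term can then have energy for three reasons. It may not be served, which is rare by Lemma~\ref{lem:host}. The chosen copy of one of its shares may be lost, which is rare because a leg borrows only one copy. Otherwise its energy is seen by a check outside $B$. The last contribution carries a very large constant, but this constant multiplies only $\mathcal E(B,\rho)$ and not $\beta(B)$.

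\begin{proof}
Take the majorities $Q_i$ from Lemma~\ref{lem:host}. Declare a leg active if it avoids $B$. For each served term $e$, choose a check $A_e$ for $e$ that uses these majorities and only active legs. Let $\Sigma_e$ be the set of shares that it uses. Then $|\Sigma_e|\le kR$, and each share lies in at most $D$ of the sets $\Sigma_e$.

The checks $A_e$, and the terms that make up the operators $H_\sigma$, are distinct elementary terms attached to edges outside $B$. Writing $Y=W|E|\,\mathcal E(B,\rho)$, we have
\begin{equation}
\label{eq:budget}
 \sum_{e\text{ served}}\tr(\rho A_e)+\sum_\sigma\tr(\rho H_\sigma)\le Y .
\end{equation}

\emph{Step 1: repair the spiders.}
Let $\Pi_\sigma$ be the projector onto the kernel of $H_\sigma$. Different spiders are different tensor factors. On each spider, measure $\{\Pi_\sigma,I-\Pi_\sigma\}$. After the second outcome, replace the spider by a fixed state in the kernel. Call the resulting state $\rho'$. It is supported on the kernel of every $H_\sigma$.

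Fix a served term $e$ and put $\Pi=\prod_{\sigma\in\Sigma_e}\Pi_\sigma$. The check $A_e$ acts only on the spiders in $\Sigma_e$ and is at most $I$. Hence
\[
 \tr(\rho'A_e)\le\tr(\rho\,\Pi A_e\Pi)+\tr(\rho(I-\Pi)).
\]
Writing $\Pi=I-(I-\Pi)$ and using $0\le A_e\le I$ gives $\Pi A_e\Pi\le2A_e+2(I-\Pi)$. By Lemma~\ref{lem:spider},
\[
 I-\Pi\le\sum_{\sigma\in\Sigma_e}(I-\Pi_\sigma)
 \le\frac1\gamma\sum_{\sigma\in\Sigma_e}H_\sigma .
\]
Summing over $e$ and using \eqref{eq:budget}, we get
\begin{equation}
\label{eq:repaired}
 \sum_{e\text{ served}}\tr(\rho'A_e)\le(2+3D/\gamma)\,Y .
\end{equation}

\emph{Step 2: find the lost copies.}
Measure the hub entries of all inactive legs. This measurement commutes with every $\Pi_\sigma$ and every $A_e$. Denote its outcome by $\zeta$ and the conditional state by $\rho'_\zeta$. The outcome determines a set $Z_\sigma$ of lost copies for each share.

Each inactive leg contributes at most one lost copy, and there are at most $\Lambda|B|$ inactive legs. Put $Z_e=\bigcup_{\sigma\in\Sigma_e}Z_\sigma$. For every outcome,
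\begin{equation}
\label{eq:lost}
 \sum_{e\text{ served}}|Z_e|\le D\sum_\sigma|Z_\sigma|\le D\Lambda|B| .
\end{equation}

\emph{Step 3: decode.}
By Lemma~\ref{lem:spider}, the state $\rho'_\zeta$ is a tensor product of the uniform superpositions of placements with a joint state of the remaining factors. These factors include copy $a$ of share $\sigma$ for every $a\notin Z_\sigma$.

For $a\in[c]$, define a state $\omega_{\zeta,a}$ of the qudits of $H$ as follows. If copy $a$ is lost for no share in $Q_i$, obtain qudit $i$ by applying $\Dec_{Q_i}$ to copy $a$ of those shares. Otherwise put qudit $i$ in a fixed state. Different qudits are decoded from different factors, so this defines a single global state.

Let $e$ be served and let $a\notin Z_e$. For each $\sigma\in\Sigma_e$, at least one placement has copy $a$ in the last cell of the leg used by $A_e$. The placements of different spiders are independent and uniform. So all these cells hold copy $a$ with probability at least $p_0=N_0^{-kR}$.

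In the decomposition \eqref{eq:legal}, the check $A_e$ is diagonal in the placements. On the event just described, it applies the same decoders as in the definition of $\omega_{\zeta,a}$ and measures $h_e$. The events for different $a$ are disjoint. Therefore
\begin{equation}
\label{eq:seen}
 \tr(\rho'_\zeta A_e)\ge p_0\sum_{a\notin Z_e}\tr(\omega_{\zeta,a}h_e).
\end{equation}

\emph{Step 4: add up.}
Let $\omega$ be the average of $\omega_{\zeta,a}$ over the outcome $\zeta$ and a uniform $a\in[c]$. By \eqref{eq:seen} and $h_e\le I$, a served term satisfies
\[
 \tr(\omega h_e)\le\frac{\EE|Z_e|}{c}+\frac{\tr(\rho'A_e)}{c\,p_0}.
\]
Each of the other terms contributes at most $1$, and there are at most $\beta(B)m/200$ of them. With \eqref{eq:repaired} and \eqref{eq:lost}, this gives
\[
 \eps(H)\le\tr(\omega H)
 \le\frac{\beta(B)}{200}+\frac{D\Lambda|B|}{cm}
 +\frac{(2+3D/\gamma)Y}{c\,p_0\,m}.
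\]
Since $|E|\le4(k+1)Mm$, the choice \eqref{eq:c} of $c$ makes the middle term at most $\beta(B)/200$. The last term is at most $C_1\mathcal E(B,\rho)$, where
\[
 C_1=\frac{4(k+1)MW(2+3D/\gamma)}{c\,p_0}.
\]
None of the quantities in $C_1$ depends on $m$, $d$ or $s$.
\end{proof}

\end{document}
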